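\documentclass[12pt,a4paper]{amsart}

\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=2.9cm]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{cnj}[thm]{Conjecture}
\newtheorem*{mainA}{Theorem \ref{thm:main} (Main Theorem)}
\newtheorem*{mainB}{Theorem \ref{thm:link}}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\C}{\mathbb{C}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Hilb}{Hilb}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\ini}{in}

\title[The Smoothable Component of the Hilbert Scheme]{Ghost Terms and the Smoothable Component of the Hilbert Scheme of Points}
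\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{14C05, 13C40, 13D02}

\begin{document}

\begin{abstract}
The smoothable component of the Hilbert scheme of $d$ points is the closure of the locus of reduced subschemes. A conjecture going back to Haiman predicts that it is normal and Cohen--Macaulay. K.~Lee showed that the Cohen--Macaulay property fails in dimension eight, which left the conjecture open for threefolds. We prove that on every smooth complex variety of dimension at least three, and for every $d\geq 188$, the smoothable component is neither normal nor Cohen--Macaulay. The counterexample is a homogeneous ideal in three variables whose Betti table has a ghost term. This term produces a second branch of smoothings, and the resulting singularity is shared by the whole linkage class of the ideal.
\end{abstract}
\maketitle

\section{Introduction}

Let $R=\C[x,y,z]$, let $\m=(x,y,z)$, and let $\Hilb^d(\A^3)$ be the Hilbert scheme of $R$-ideals of colength $d$. An ideal is \textit{smoothable} if it is a limit of ideals of $d$ distinct points. The smoothable ideals form a variety $H_d$ of dimension $3d$, which is called the \textit{smoothable} (or \textit{principal}) \textit{component}. The same definition applies with any smooth variety in place of $\A^3$. On a surface the whole Hilbert scheme is smooth (\cite{F68}), whereas $\Hilb^d(\A^3)$ is singular for $d\geq 4$ and reducible for $d\geq 78$ (\cite{I72}, \cite{I84}).

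The best understood points of $H_d$ are the \textit{licci} ideals, those in the linkage class of a complete intersection. By \cite{B81}, they head the following chain of conditions on a point of $H_d$, which ends with Serre's condition:
\[ \fbox{ $\text{licci}\Rightarrow\text{smooth}\Rightarrow\text{normal or Cohen--Macaulay}\Rightarrow (S_2).$ } \]
Haiman's proof of the $n!$ conjecture rests on the geometry of points in the plane, and he proposed that part of this geometry survives in higher dimension. For threefolds the expectation is recorded by Jelisiejew, Ramkumar, and Sammartano in the following form.

\begin{cnj}[\cite{H01}, Section 5.2; see \cite{JRS24}, Section 1] \label{Haiman}
The smoothable component of the Hilbert scheme of points on a smooth threefold is normal and Cohen--Macaulay.
\end{cnj}

For small $d$ the singularities were described by Katz in \cite{K94} and by Hu in \cite{Hu21}, and they agree with the conjecture. Using linkage, \cite{JRS24} finds infinite families of further points at which the singularity is that of the cone over the Grassmannian $\mathrm{Gr}(2,6)$. In the negative direction, Lee proved in \cite{L10} that the smoothable component of $\Hilb^9(\A^8)$ is not Cohen--Macaulay. We know of no earlier example on a threefold for which either property fails.

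The difficulty is that $H_d$ is defined as a closure. Its local equations are not known, and a large tangent space to the Hilbert scheme may come from other components or from nilpotents. We avoid equations by counting branches. Call a smoothable ideal $J$ a lifting of a homogeneous ideal $I$ if $I$ is the ideal of top-degree forms of $J$ (see Definition \ref{lifting} for the precise statement). For suitable Hilbert functions, an isolated lifting of $I$ gives a branch of $H_d$ that contains no other lifting.

Our example loosely resembles Keyton's construction in \cite{Key19} of licci ideals that are not sequentially bounded licci. There, one non-generic relation is forced into an otherwise well-understood resolution, and the degrees in the Betti table are then used to control every permitted link. The delicate point is the behavior of \textit{ghost terms}, which are equal summands in consecutive steps of a resolution. We work with deformations in place of links. We build a set of $188$ points that cannot be moved nontrivially without changing its ideal $I$ of top-degree forms, and we force a ghost term $R(-10)$ into the minimal resolution of $I$. The ghost term gives $I$ a second lifting. Our results are the following.

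\begin{mainA}
Let $d\geq 188$, and let $Y$ be a smooth complex quasi-projective variety of dimension at least $3$. Then the smoothable component of $\Hilb^d(Y)$ is (i.) not normal and (ii.) not Cohen--Macaulay.
\end{mainA}

\begin{mainB}
There is a homogeneous $\m$-primary $R$-ideal $I$ with Hilbert function $(1,3,6,10,15,21,28,36,45,23)$ such that every ideal in the linkage class of $I$ in $R_\m$ is smoothable, and is a point at which the smoothable component fails $(S_2)$.
\end{mainB}

Thus both halves of Conjecture \ref{Haiman} are false, and by Fogarty's theorem the bound on the dimension is sharp. We do not know the least $d$ for which either property fails. As an application, Haiman's description of the powers of the ideal of alternating polynomials does not extend from two sets of variables to three (Corollary \ref{alternants}). No proof below uses a computer.

Several other ingredients have precedents. The homogeneous ideals we use are the very compressed ideals of \cite{I72}. The map sending a set of points to its ideal of top-degree forms was used to study their smoothability in \cite{DJNT17}, and contracting torus actions on Hilbert schemes of points are developed in \cite{J19}. Our rigidity condition says that the cone over the points has no nontrivial first-order deformations of degree $-1$, a condition of the kind studied in \cite{P74}. The points are built on the interpolation lattices of \cite{CY77}, and the uniqueness argument in Section 4 is modeled on that of Chiantini and Ciliberto for secant varieties (\cite{CC02}, \cite{CC06}).

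Section 2 relates branches of $H_d$ to liftings, and liftings to infinitesimal motions of points. Section 3 constructs the example and proves that $H_d$ is not normal. Section 4 shows that $188$ general points are determined by their top-degree forms, up to translation and scaling, and deduces that $H_d$ is not Cohen--Macaulay. Section 5 treats linkage and alternating polynomials. The linear algebra that proves rigidity is in Appendix A.


\section{Liftings and Rigid Configurations}

Here we describe $H_d$ near a homogeneous ideal lying between $\m^{10}$ and $\m^9$. The component $H_d$ always has its reduced structure. A \textit{homothety} of $\A^3$ is a map $p\mapsto cp+b$ with $c\in\C^*$ and $b\in \C^3$. Note that $\dim R_{\leq 8}=165$ and $\dim R_{\leq 9}=220$.

\begin{defn}
An ideal $J$ of colength $d$ is \textit{admissible} if $R_{\leq 8}\to R/J$ is injective and $R_{\leq 9}\to R/J$ is surjective. We write $\ini(J)$ for the ideal generated by the top-degree forms of the elements of $J$.
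\end{defn}

If $J$ is admissible, then $\ini(J)=(\overline V)+\m^{10}$ for a subspace $\overline V\subseteq R_9$ of dimension $220-d$. We may therefore regard $\ini(J)$ as a point of a Grassmannian. It is unchanged by homotheties, and it is the limit of $J$ as $\A^3$ is contracted to the origin. In particular, $\ini(J)$ is smoothable whenever $J$ is.

\begin{defn} \label{lifting}
Let $I$ be a homogeneous admissible ideal. A \textit{lifting} of $I$ is a homothety class of smoothable admissible ideals $J$ such that $\ini(J)=I$ and $J$ is not a translate of $I$.
\end{defn}

Fix a smoothable homogeneous admissible ideal $I$ and a monomial basis $\Delta$ of $R/I$. The ideals $J$ for which $\Delta$ is a basis of $R/J$ form an affine open subset $U$ of $\Hilb^d(\A^3)$. These are exactly the admissible $J$ for which $\Delta$ is a basis of $R/\ini(J)$, so $U$ is stable under homotheties. The coordinate ring of $U$ is generated by the coefficients that express the monomials outside $\Delta$ in the basis $\Delta$. Since those monomials have degree at least $9$ and the members of $\Delta$ have degree at most $9$, scaling gives this ring a nonnegative grading.

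Let $X\subseteq U\cap H_d$ be the locus of subschemes with barycenter at the origin. Then
\[ U\cap H_d\cong X\times\A^3, \]
and $X$ is the spectrum of a nonnegatively graded domain of dimension $3d-3$. Its degree zero part is the coordinate ring of the variety $Z\subseteq X$ of homogeneous ideals, and the projection $\pi:X\to Z$ is $J\mapsto\ini(J)$. The induced map
\begin{equation} \label{proj}
\PP(X):=(X\setminus Z)/\C^*\longrightarrow Z
\end{equation}
is projective, and its fibers are the sets of liftings.

\begin{thm}[Hartshorne, \cite{H62}] \label{connected}
The spectrum of a Noetherian local ring satisfying $(S_2)$ remains connected after a closed subset of codimension at least $2$ is removed.
\end{thm}

\begin{prop} \label{branches}
Suppose that $I$ has at least two liftings, and that one of them is an isolated point of its fiber in (\ref{proj}).
\begin{enumerate}[i.]
\item The variety $H_d$ is analytically reducible at $I$. In particular, it is not normal there.
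\item If every ideal in some dense open set $Z^\circ\subseteq Z$ has only one lifting, then $H_d$ fails $(S_2)$ at $I$.
\end{enumerate}
\end{prop}

\begin{proof}
It suffices to prove both statements for $X$. The fiber of (\ref{proj}) over $I$ is disconnected and the map is proper. Hence $I$ has an analytic neighborhood $O\subseteq Z$ whose preimage in $\PP(X)$ is a disjoint union $Y_1\sqcup Y_2$ of open sets, each meeting that fiber. Accordingly, $\pi^{-1}(O)\setminus Z=C_1\sqcup C_2$. Since $Z$ is nowhere dense in $X$, each closure $\overline{C_i}$ is a union of irreducible components of the analytic space $\pi^{-1}(O)$, and the two closures cover this space. Both contain $I$, and they have no common component. This proves i.

A point of $\overline{C_1}\cap\overline{C_2}$ lies in $Z$. It also lies in the images of both $Y_1$ and $Y_2$, because these images are closed in $O$. Such a point has two liftings. Under the hypothesis of ii., it follows that $\overline{C_1}\cap\overline{C_2}\subseteq Z\setminus Z^\circ$, which has codimension at least $2$ in $X$. By Theorem \ref{connected}, the analytic local ring of $X$ at $I$ fails $(S_2)$, and therefore so does the algebraic local ring.
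\end{proof}

\subsection{Infinitesimal Motions}
We now give a linear test for a lifting to be isolated. Let $E$ be a vector space of dimension $4$, and let $S$ be the ring of polynomial functions on $E$. A \textit{configuration} $P=(p_1,\dots,p_d)$ is a sequence of distinct points of $\PP(E)$, represented by vectors. It is \textit{admissible} if evaluation at these vectors is injective on $S_8$ and maps $S_9$ onto $\C^d$. In this case we set
\[ V(P)=\ker(S_9\to\C^d)\qquad\text{and}\qquad B(P)=\operatorname{coker}(S_8\to \C^d), \]
and we let $\eps_i\in B(P)$ be the class of the $i$th unit vector.

A \textit{motion} of $P$ is an element $v=(v_i)$ of $\bigoplus_i E/\C p_i$. It is \textit{constant} if one vector of $E$ represents every $v_i$. Define
\[ \rho_P(v)\in\Hom(V(P),B(P))\qquad\text{by}\qquad \rho_P(v)(F)=\sum_i \partial_{v_i}F(p_i)\,\eps_i . \]
This is well defined by Euler's formula. Rescaling the vectors $p_i$ changes these data only by the evident isomorphism. Constant motions lie in the kernel of $\rho_P$, since a derivative of $F$ belongs to $S_8$. We write $T(P)$ for the image of $\rho_P$, and $T_i(P)$ for the image of the summand $E/\C p_i$. Every map in $T_i(P)$ has rank at most one.

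\begin{defn} \label{rigid}
Let $P$ be an admissible configuration.
\begin{enumerate}[i.]
\item $P$ is \textit{rigid} if the kernel of $\rho_P$ consists of the constant motions.
\item $P$ is \textit{firm at} $p_i$ if there is a nonzero $u\in E/\C p_i$ with the following property. Set $V_u=\{F\in V(P):\partial_uF(p_i)=0\}$. Then every motion $v$ with $\rho_P(v)(V_u)\subseteq\C\eps_i$ is constant on the points other than $p_i$.
\end{enumerate}
\end{defn}

Rigidity is an open condition. If $P$ is rigid, then $E/\C p_i\to T_i(P)$ is an isomorphism, so $\eps_i\neq0$ and $V_u$ is a hyperplane of $V(P)$. Firmness then says that the map
\[ \textstyle\bigoplus_{j\neq i}E/\C p_j\longrightarrow\Hom(V_u,B(P)/\C\eps_i) \]
has the smallest possible kernel. Hence firmness at $p_i$ is an open condition on rigid configurations.

Choose coordinates $x,y,z,w$ on $E$, identify $\A^3$ with $\{w=1\}$, and set $H_\infty=\{w=0\}$. A configuration $P$ in $\A^3$ is admissible exactly when its ideal $J_P\subseteq R$ is. Restriction to $H_\infty$ maps $V(P)$ isomorphically onto $\overline V(P):=\ini(J_P)_9$. Let $\varphi$ be the map $P\mapsto\overline V(P)$ to the Grassmannian.

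\begin{lem} \label{differential}
There is a natural identification $B(P)=R_9/\overline V(P)$, under which the differential of $\varphi$ at $P$ is $-\rho_P$. If $P$ is rigid, then $\varphi$ has rank $3d-4$ at $P$, and $J_P$ is an isolated lifting of $\ini(J_P)$.
\end{lem}

\begin{proof}
Since $w(p_i)=1$ for all $i$, we have $B(P)=S_9/(V(P)+wS_8)=R_9/\overline V(P)$. The tangent space to $\A^3$ at $p_i$ is $H_\infty\cong E/\C p_i$. If $F\in V(P)$ and $\tau^2=0$, then $F+\tau G$ vanishes at every $p_i+\tau v_i$ exactly when $G(p_i)=-\partial_{v_i}F(p_i)$ for all $i$. This gives the differential. If $P$ is rigid, the fiber of $\varphi$ has a tangent space of dimension $4$ at $P$. The fiber contains the homothety orbit of $P$, which has dimension $4$, so the two agree near $P$.
\end{proof}


\section{A Special Configuration of 188 Points}

We start from the $165$ triple intersections of eleven planes, for which interpolation is explicit. We add two points to each plane to obtain rigidity, and one more point to obtain firmness. One pair of added points is put in special position, and this creates the ghost term.

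\subsection{Construction of the Example}
Let $E$ be the space of polynomials of degree at most $3$ in a variable $t$. Choose general numbers $t_0,\dots,t_{10}$ and $s_1,\dots,s_5$, and define linear forms on $E$ by $\ell_a(f)=f(t_a)$. Set
\[ g_{0,1}=(t-s_1)(t-s_2),\qquad g_{0,2}=(t-s_1)(t-s_3),\qquad g_{0,3}=(t-s_4)(t-s_5). \]
For $1\leq a\leq 10$, let $g_{a,1}$ and $g_{a,2}$ be general monic quadratics.

\begin{defn} \label{special}
The configuration $P^\star$ consists of the $165$ \textit{vertices}
\[ p_{abc}=(t-t_a)(t-t_b)(t-t_c),\qquad 0\leq a<b<c\leq 10, \]
and the $23$ \textit{added points} $p_{a,j}=(t-t_a)g_{a,j}$. We also set
\[ p_\infty=(t-t_0)(t-s_2)(t-s_3), \]
which is not a point of $P^\star$.
\end{defn}

Let $\Pi=\ell_0\cdots\ell_{10}$. The form $L_{abc}=\Pi/(\ell_a\ell_b\ell_c)$ vanishes at every vertex except $p_{abc}$. So these $165$ forms are a basis of $S_8$, and evaluation at the vertices is an isomorphism on $S_8$. The $55$ forms $F_{bc}=\Pi/(\ell_b\ell_c)$ vanish at all vertices. They are independent, because $F_{bc}$ is the only one that is nonzero on the line $\ell_b=\ell_c=0$. Since $220-165=55$, they are a basis of the space $W$ of forms of degree $9$ through the vertices.

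We write a linear functional $N$ on $W$ as the function $N(bc)=N(F_{bc})$ on unordered pairs. Suppose $p\in E$ vanishes at $t_a$ and at no other $t_b$. Then evaluation at $p$ is a nonzero multiple of the functional $N_p$ given by
\begin{equation} \label{Np}
N_p(ab)=\frac1{p(t_b)}\quad(b\neq a),\qquad N_p(bc)=0\quad(b,c\neq a).
\end{equation}
The next proposition is proved in Appendix A.

\begin{prop} \label{star rigid}
The functionals $N_p$ of the $23$ added points are linearly independent, so $P^\star$ is admissible. Moreover, $P^\star$ is rigid, and it is firm at $p_{0,3}$.
\end{prop}

Let $P^-$ be the configuration obtained from $P^\star$ by deleting $p_{0,1}$. It is also admissible, and $V(P^\star)$ is a hyperplane in $V(P^-)$.

\begin{lem} \label{base point}
We have $V(P^\star)=\{F\in V(P^-):F(p_\infty)=0\}$.
\end{lem}

\begin{proof}
Set $D=(t-t_0)(t-s_1)(t-s_2)(t-s_3)$. Then
\[ \frac1{p_{0,1}}=\frac{t-s_3}D,\qquad \frac1{p_{0,2}}=\frac{t-s_2}D,\qquad \frac1{p_\infty}=\frac{t-s_1}D . \]
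By (\ref{Np}), the functional $N_{p_\infty}$ is a combination of $N_{p_{0,1}}$ and $N_{p_{0,2}}$ with both coefficients nonzero. So a form in $V(P^-)$ vanishes at $p_\infty$ if and only if it vanishes at $p_{0,1}$.
\end{proof}

Choose coordinates $x,y,z,w$ on $E$ so that $w$ vanishes at $p_\infty$ and at no point of $P^\star$. Then $P^\star$ is a configuration in $\A^3$, and we set
\begin{equation} \label{the ideal}
I=\ini(J_{P^\star})=(\overline V(P^\star))+\m^{10}.
\end{equation}
The $32$ generators of $I$ of degree $9$ have the common zero $p_\infty$, so $I$ needs a generator of degree $10$. They also have linear syzygies, since $3\cdot32>66=\dim R_{10}$. Thus $R(-10)$ is a ghost term in steps $1$ and $2$ of the minimal resolution of $R/I$. We now use it to split a point off the origin.

\begin{prop} \label{second lifting}
The ideal $I$ has a lifting that is not reduced.
\end{prop}

\begin{proof}
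Let $I^-=\ini(J_{P^-})$, a smoothable $\m$-primary ideal of colength $187$. Let $o\in\A^3$ be the point whose coordinates are the $x,y,z$-coordinates of the vector $p_\infty$. It is not the origin. Set $J=I^-\cap\m_o$, where $\m_o$ is the ideal of $o$. This ideal defines the disjoint union of a smoothable scheme and a point, so it is smoothable of colength $188$. It is not reduced.

The elements of $J$ of degree at most $9$ are the forms in $\overline V(P^-)$ that vanish at $o$. By Lemma \ref{base point}, they are exactly the elements of $\overline V(P^\star)$. Hence $J\cap R_{\leq8}=0$, and the image of $R_{\leq 9}$ in $R/J$ has dimension $220-32=188$. Therefore $J$ is admissible and $\ini(J)=I$.
\end{proof}

\begin{thm} \label{thm:main}
Let $d\geq 188$, and let $Y$ be a smooth complex quasi-projective variety of dimension at least $3$. Then the smoothable component of $\Hilb^d(Y)$ is (i.) not normal and (ii.) not Cohen--Macaulay.
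\end{thm}

\begin{proof}[Proof of i.]
By Proposition \ref{star rigid} and Lemma \ref{differential}, the ideal $J_{P^\star}$ is an isolated lifting of $I$. Proposition \ref{second lifting} gives another lifting. So $H_{188}$ is not normal at $I$, by Proposition \ref{branches}.i.

To pass to the general case, we show that the smoothable component of $\Hilb^d(Y)$ has a germ that is the product of the germ $(H_{188},I)$ with a smooth germ. Let $n=\dim Y$. The subschemes of $\A^n$ of length $188$ that project isomorphically into $\A^3$ form an open subset of $\Hilb^{188}(\A^n)$. This subset is a vector bundle over $\Hilb^{188}(\A^3)$, and its locus of reduced subschemes is the preimage of the corresponding locus in the base. This settles $Y=\A^n$ with $d=188$. An analytic chart carries the germ to any $Y$. Finally, adding $d-188$ distinct points away from the support multiplies the germ by a smooth factor.
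\end{proof}


\section{Proof of the Main Theorem}

It remains to see that the branch through $J_{P^\star}$ meets the other branches in codimension at least two. Throughout this section $d=188$, and $X$ and $Z$ are the varieties attached in Section 2 to the ideal (\ref{the ideal}).

\begin{proof}[Proof of Theorem \ref{thm:main}.ii]
We have shown that $I$ has an isolated lifting and a second lifting. By Proposition \ref{unique} below, a general ideal in $Z$ has only one lifting. Hence $H_{188}$ fails $(S_2)$ at $I$ by Proposition \ref{branches}.ii, and in particular it is not Cohen--Macaulay. The general case follows as in the proof of i.
\end{proof}

The proof of Proposition \ref{unique} compares two configurations with the same top-degree forms while the plane at infinity moves. We need two lemmas about the subspaces $T_i(P)$. The first says that they cannot be deformed inside $T(P)$, and the second says that they determine $P$.

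\begin{lem} \label{isolated block}
Assume $P$ is rigid and firm at $p_i$. If $T'\subseteq T(P)$ is a three-dimensional subspace of maps of rank at most one, and $T'$ is sufficiently close to $T_i(P)$, then $T'=T_i(P)$.
\end{lem}

\begin{proof}
Take $u$ as in Definition \ref{rigid}.ii, and let $f\in T_i(P)$ be its image. The map $f$ has kernel $V_u$ and image $\C\eps_i$. The tangent space at $f$ to the variety of maps of rank one consists of the maps sending $V_u$ into $\C\eps_i$. By firmness, it meets $T(P)$ exactly in $T_i(P)$. Hence the locus of rank one maps in $T(P)$ coincides with $T_i(P)$ in a neighborhood of $f$. A subspace $T'$ close to $T_i(P)$ meets this neighborhood in a nonempty open subset of $T'$, so $T'\subseteq T_i(P)$.
\end{proof}

\begin{lem} \label{reconstruct}
Let $P$ and $Q$ be rigid configurations, and assume that any $165$ points of $P$ impose independent conditions on $S_8$. Let $\alpha:V(Q)\to V(P)$ and $\beta:B(Q)\to B(P)$ be isomorphisms such that $\beta\, T_i(Q)\,\alpha^{-1}=T_i(P)$ for all $i$. Then there is an $h\in\GL(E)$ with
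\[ \alpha(F)=F\circ h\qquad\text{for all }F\in V(Q). \]
If $(Q,\alpha,\beta)$ is close to $(P,\mathrm{id},\mathrm{id})$, then $h$ may be taken close to the identity.
\end{lem}

\begin{proof}
There are unique isomorphisms $A_i:E/\C p_i\to E/\C q_i$ such that $A=\bigoplus A_i$ satisfies $\beta\rho_Q(Av)\alpha^{-1}=\rho_P(v)$ for all $v$. Then $A$ maps $\ker\rho_P$ onto $\ker\rho_Q$. Both kernels are copies of $E$, so a single $h_0\in\GL(E)$ induces every $A_i$. In particular, $h_0p_i\in\C q_i$. After replacing $Q$ by $h_0^{-1}Q$, we may assume that $Q=P$ and that $\beta\rho_P(v)=\rho_P(v)\alpha$ for all $v$.

Taking $v$ supported at $p_i$ gives scalars $c_i$ with
\[ \beta\eps_i=c_i\eps_i\qquad\text{and}\qquad \nabla(\alpha F)(p_i)=c_i\nabla F(p_i)\quad\text{for all }F\in V(P). \]
By the hypothesis on $P$, any $23$ of the vectors $\eps_i$ are a basis of $B(P)$. So the $c_i$ all have the same value $c$. The partial derivatives of $\alpha F-cF$ are then forms of degree $8$ vanishing on $P$, whence $\alpha F=cF$. We obtain $h$ by multiplying $h_0$ by a ninth root of $c$. The last statement holds because $h_0$ and $c$ depend continuously on the data.
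\end{proof}

For an admissible configuration $P$, let $\nu_P:E\to V(P)^*$ be the evaluation map. We claim that a general configuration $P$ in $\A^3$ has the following properties.
\begin{enumerate}[(1.)]
\item $P$ is rigid, and firm at each of its points.
\item Any $165$ points of $P$ impose independent conditions on $S_8$.
\item The only common zeros of $V(P)$ in $\PP(E)$ are the points of $P$.
\item The differential of $\nu_P$ is injective at some point of $H_\infty$.
\end{enumerate}
Property (1.) follows from Proposition \ref{star rigid} by openness and by permuting the points, and (2.) is clear. For the others we use the generalized trisecant lemma (\cite{CC02}, Proposition 2.6): if a nondegenerate irreducible complex variety in $\PP^r$ has dimension $n$, then the span of $m\leq r-n$ general points of the variety meets it only in those points. Apply this to the ninth Veronese embedding of $\PP(E)$ in $\PP^{219}$. With $m=188$ we get (3.). With $m=189$ we find that the rational map defined by $V(P)$ is generically injective. So $\nu_P$ is an immersion at a general point of $E$, and (4.) holds after a general projective transformation of $P$.

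\begin{prop} \label{unique}
There is a dense open set $Z^\circ\subseteq Z$ in which every ideal has only one lifting.
\end{prop}

\begin{proof}
Properties (1.)--(4.) are preserved by permutations and homotheties. So there is a $\C^*$-stable dense open set $X^\circ\subseteq X$ consisting of ideals of configurations with these properties. By Lemma \ref{differential}, $\dim Z=3d-4$. The set $X\setminus(X^\circ\cup Z)$ has dimension at most $3d-4$ and is a union of one-dimensional $\C^*$-orbits, so its image in $Z$ has dimension at most $3d-5$. Let $Z^\circ$ be the set of smooth points of $Z$ outside the closure of this image. Every lifting of an ideal in $Z^\circ$ is then represented by a configuration satisfying (1.)--(4.).

Let $P$ and $Q$ be two such configurations with $\varphi(P)=\varphi(Q)\in Z^\circ$. Let $\alpha:V(Q)\to V(P)$ be the isomorphism that matches forms with the same restriction to $H_\infty$. We show in two steps that $P$ and $Q$ differ by a homothety and a permutation. \\

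\noindent\textbf{Step 1:} For every $g\in\GL(E)$ near the identity, there is a $j_g\in\GL(E)$, tending to the identity with $g$, such that
\begin{equation} \label{planes}
\alpha(F)=F\circ j_g\quad\text{on }g^{-1}H_\infty,\qquad\text{for all }F\in V(Q).
\end{equation}

The map $\varphi$ is a submersion onto $Z$ at $Q$. So there is a holomorphic family of configurations $Q_g$ with $Q_1=Q$ and $\varphi(Q_g)=\varphi(gP)$. Lemma \ref{differential} identifies $V(Q_g)$ with $V(gP)$, and $B(Q_g)$ with $B(gP)$. Under these identifications $T(Q_g)=T(gP)$, because both are the tangent space to $Z$. Transporting by $g$, we obtain isomorphisms
\[ \alpha_g:V(Q_g)\to V(P)\qquad\text{and}\qquad\beta_g:B(Q_g)\to B(P) \]
that depend holomorphically on $g$ and carry $T(Q_g)$ onto $T(P)$. Here $\alpha_1=\alpha$, and $\alpha_g(G)=G\circ g$ on $g^{-1}H_\infty$.

The pair $(\alpha_1^{-1}\alpha_g,\beta_1^{-1}\beta_g)$ carries $T(Q_g)$ onto $T(Q)$, and it is the identity at $g=1$. By Lemma \ref{isolated block}, for $g$ near the identity it carries $T_i(Q_g)$ onto $T_i(Q)$ for every $i$. By Lemma \ref{reconstruct}, there is an $h_g$ near the identity with $\alpha^{-1}\alpha_g(G)=G\circ h_g$ for all $G\in V(Q_g)$. For $F\in V(Q)$ this gives $\alpha(F)=\alpha_g(F\circ h_g^{-1})$. So (\ref{planes}) holds with $j_g=h_g^{-1}g$. \\

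\noindent\textbf{Step 2:} There is a $\psi\in\GL(E)$ that is the identity on $H_\infty$ and satisfies $\alpha(F)=F\circ\psi$ for all $F\in V(Q)$. \\

Use $\alpha$ to identify $V(P)^*$ with $V(Q)^*$. Then (\ref{planes}) says that $\nu_P=\nu_Q\circ j_g$ on $g^{-1}H_\infty$. By (4.), there is a nonzero $e\in H_\infty$ with a neighborhood $O\subseteq E$ on which $\nu_Q$ is an embedding. The hyperplanes $g^{-1}H_\infty$ cover a neighborhood of $e$. Hence
\[ \psi=(\nu_Q|_O)^{-1}\circ\nu_P \]
is a holomorphic map near $e$, and it agrees with the linear map $j_g$ on $g^{-1}H_\infty$.

Fix a point near $e$. The second derivative of $\psi$ at this point is a vector-valued quadratic form, and it vanishes on every hyperplane $g^{-1}H_\infty$ through the point. The union of these hyperplanes has nonempty interior, so the second derivative is zero. Thus $\psi$ is affine. It is the identity on $H_\infty$, so it is linear. The equation $\nu_P=\nu_Q\circ\psi$ now holds on all of $E$, and $\psi$ is invertible by property (4.) of $P$. This completes Step 2. \\

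By (3.), the map $\psi$ sends the points of $P$ onto the points of $Q$. Since $\psi$ is the identity on $H_\infty$, it acts on $\A^3$ as a homothety. So $P$ and $Q$ give the same lifting.
\end{proof}


\section{Linkage and Alternating Polynomials}

Two $\m$-primary ideals $I_1$ and $I_2$ are \textit{directly linked} in $R_\m$ if $I_2=(\mathbf f):I_1$ and $I_1=(\mathbf f):I_2$ for a regular sequence $\mathbf f=f_1,f_2,f_3$ in $R_\m$ (\cite{PS74}). It is known that linked ideals have the same deformation theory up to smooth factors (see \cite{B81} and \cite{JRS24}). We include the short argument, since we need it for the smoothable component.

\begin{lem} \label{link lemma}
Let $I_1$ and $I_2$ be directly linked $\m$-primary ideals of colengths $d_1$ and $d_2$. If $I_1$ is smoothable, then so is $I_2$, and the germs $(H_{d_1},I_1)$ and $(H_{d_2},I_2)$ become isomorphic after each is multiplied by a smooth germ.
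\end{lem}

\begin{proof}
We may assume the $f_i$ are polynomials of degree at most $D$, where $D>d_1+d_2$. Let $\mathbf f'$ range over a small neighborhood of $\mathbf f$ in $(R_{\leq D})^3$. The zeros of $\mathbf f'$ in a small ball around the origin form a finite flat family $\mathcal C$ of local complete intersections. Let $\mathcal H_i$ be the germ at $(\mathbf f,I_i)$ of the relative Hilbert scheme of $d_i$ points in $\mathcal C$. Since the fibers are Gorenstein, $\mathcal O_{\mathcal C}$ is isomorphic to its dual over the base, and the annihilator of an ideal is its orthogonal complement. Taking annihilators therefore gives an isomorphism $\mathcal H_1\cong\mathcal H_2$ over the base.

Polynomials of degree at most $D$ surject onto every quotient of $R$ of length $d_i$. So $\mathcal H_i$ is a germ of a vector bundle over $\Hilb^{d_i}(\A^3)$. By Bertini's theorem, a general triple $\mathbf f'$ vanishing on $d_i$ distinct points defines a reduced scheme. Conversely, a subscheme of a finite reduced scheme is reduced. Hence the preimage of $H_{d_i}$ in $\mathcal H_i$ is the closure of the locus where the fiber of $\mathcal C$ is reduced. The isomorphism $\mathcal H_1\cong\mathcal H_2$ preserves this locus.
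\end{proof}

\begin{thm} \label{thm:link}
There is a homogeneous $\m$-primary $R$-ideal $I$ with Hilbert function $(1,3,6,10,15,21,28,36,45,23)$ such that every ideal in the linkage class of $I$ in $R_\m$ is smoothable, and is a point at which the smoothable component fails $(S_2)$.
\end{thm}

\begin{proof}
Take the ideal (\ref{the ideal}). In Section 4 we showed that $H_{188}$ fails $(S_2)$ at $I$. Now apply Lemma \ref{link lemma} along a chain of links.
\end{proof}

Next let $\mathbf x_1,\dots,\mathbf x_d$ be $n$-tuples of variables, permuted by the symmetric group $\mathfrak S_d$. Let $\mathfrak a\subseteq\C[\mathbf x_1,\dots,\mathbf x_d]$ be the ideal generated by the alternating polynomials. For $n=2$, Haiman proved in \cite{H01} that
\begin{equation} \label{powers}
\mathfrak a^m=\bigcap_{i<j}(\mathbf x_i-\mathbf x_j)^m\qquad\text{for all }m\geq1.
\end{equation}

\begin{cor} \label{alternants}
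If $n\geq3$ and $d\geq188$, then for all large $m$ the ideal $\mathfrak a^m$ is not integrally closed. In particular, the equality in (\ref{powers}) fails for all large $m$.
\end{cor}

\begin{proof}
Let $\mathfrak b$ be the ideal of the invariant ring spanned by the products of two alternating polynomials. By the main theorem of \cite{ES14}, the smoothable component of $\Hilb^d(\A^n)$ is the blow-up of $\mathfrak b$. Averaging over $\mathfrak S_d$ shows that $\mathfrak b^m=(\mathfrak a^{2m})^{\mathfrak S_d}$. So the smoothable component is the quotient of the blow-up of $\mathfrak a$ by $\mathfrak S_d$, and by Theorem \ref{thm:main}.i the blow-up of $\mathfrak a$ is not normal.

The module $\bigoplus_m\overline{\mathfrak a^m}/\mathfrak a^m$, where the bar denotes integral closure, is finitely generated over the Rees algebra of $\mathfrak a$. If it vanished in one sufficiently large degree, it would vanish in all larger degrees, and the blow-up would be normal. Finally, the right side of (\ref{powers}) is integrally closed.
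\end{proof}


\appendix
\section{Rigidity of the Special Configuration}

This appendix proves Proposition \ref{star rigid}. We keep the notation of Section 3 and abbreviate $p_*=p_{0,3}$ and $g_*=g_{0,3}$. By the generality of our choices, the following conditions hold.
\begin{itemize}
\item Each $g_{a,j}$ has simple roots, and none of them is one of the $t_b$.
\item For $a\geq1$, the quadratics $g_{a,1}$ and $g_{a,2}$ are coprime, and their span does not contain $g_*$.
\item For $j\neq j'$, the ratio $g_{a,j}/g_{a,j'}$ takes distinct values at $t_0,\dots,t_{10}$.
\end{itemize}
We will check firmness with the vector $u=t-t_0$. Define one more functional $N_u$ on $W$ by
\[ N_u(0b)=\frac{1}{(t_b-t_0)g_*(t_b)^2}\quad(b\neq0),\qquad N_u(bc)=0\quad(b,c\neq0). \]
On the plane $\ell_0=0$, which contains $p_*$ and $u$, a form $F=\sum\lambda_{bc}F_{bc}$ equals $(\Pi/\ell_0)\sum_b\lambda_{0b}/\ell_b$. So if $F(p_*)=0$, then $\partial_uF(p_*)$ is a fixed nonzero multiple of $N_u(F)$. It follows that $V_u$ is the common kernel in $W$ of the $24$ functionals $N_{p_{a,j}}$ and $N_u$. We say that $N_{p_{a,j}}$ \textit{belongs to} $a$, and that $N_u$ belongs to $0$. A functional belonging to $a$ vanishes on all pairs that do not contain $a$.

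\begin{lem} \label{independence}
Fix $a$, and let $p=(t-t_a)g$ and $p'=(t-t_a)g'$ be two distinct added points on the plane $\ell_a=0$. On the $45$ pairs not containing $a$, define
\[ h(bc)=p(t_b)p(t_c)\qquad\text{and}\qquad h'(bc)=p'(t_b)p'(t_c). \]
Let $N$ run through the functionals that do not belong to $a$. Then the constant function $1$ and all the products $hN$ and $h'N$ are linearly independent as functions on these pairs.
\end{lem}

\begin{proof}
Let $\Lambda=\{1,\dots,10\}\setminus\{a\}$. The assertion is an open condition on the quadratics $g_{b,j}$ with $b\in\Lambda$, so it suffices to check it in a limit. Order $\Lambda$ cyclically, and let $b_1,\dots,b_4$ be the four elements following $b$. Since $|\Lambda|\geq9$, the pairs $\{b,b_i\}$ are all distinct. Take
\[ g_{b,1}=(t-t_{b_1}-\tau)(t-t_{b_2}-\tau)\qquad\text{and}\qquad g_{b,2}=(t-t_{b_3}-\tau)(t-t_{b_4}-\tau). \]
As $\tau\to0$, the function $\tau N_{p_{b,1}}$ tends to a function that is nonzero exactly on the two pairs $bb_1$ and $bb_2$. The ratio $h/h'$ takes different values on these pairs. So the products of this limit with $h$ and $h'$ span all functions supported on them. The same holds for $N_{p_{b,2}}$ and the pairs $bb_3$ and $bb_4$. It is therefore enough to show that the remaining functions are independent on the pairs not of the form $bb_i$. \\

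\noindent\textbf{Case 1:} $a=0$. Only $40$ of the $45$ pairs have been used, and the only remaining function is $1$. \\

\noindent\textbf{Case 2:} $a\neq0$. The unused pairs are the nine pairs $0c$ with $c\in\Lambda$. A relation among the nine remaining functions says that
\begin{equation} \label{nine}
\kappa+\frac{t-t_a}{t-t_0}\left(\frac{A_1}{g_{0,1}}+\frac{A_2}{g_{0,2}}+\frac{A_3}{g_*}+\frac{A_4}{g_*^2}\right)
\end{equation}
vanishes at the nine numbers $t_c$, where $\kappa\in\C$ and each $A_i$ lies in the span of $g$ and $g'$. Multiplying (\ref{nine}) by $(t-t_0)(t-s_1)(t-s_2)(t-s_3)g_*^2$ gives a polynomial of degree at most $8$. So (\ref{nine}) is identically zero.

Setting $t=t_a$ gives $\kappa=0$. The poles at $s_4$ and $s_5$ show that $g_*$ divides $A_4$, so $A_4=0$. In the same way $A_3=0$. We are left with $(t-s_3)A_1+(t-s_2)A_2=0$. Thus $A_1=(t-s_2)m$ and $A_2=-(t-s_3)m$ with $\deg m\leq1$. If $m\neq0$, these two polynomials span the same space as $g$ and $g'$. This is impossible, because $g$ and $g'$ are coprime and have degree $2$. So the relation is trivial.
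\end{proof}

\begin{proof}[Proof of Proposition \ref{star rigid}]
By Lemma \ref{independence} with $a=0$, a relation among the $24$ functionals can involve only those belonging to $0$. These are independent by the same lemma with $a=1$. Hence $P^\star$ is admissible.

Let $v$ be a motion of $P^\star$, and let $\theta^a_{bc}$ be the value of $\ell_a$ on the component of $v$ at $p_{abc}$. The form $F_{bc}$ is singular at every vertex other than the $p_{abc}$, and its derivative along $v$ at $p_{abc}$ is $\theta^a_{bc}L_{abc}(p_{abc})$. So the unique form of degree $8$ that agrees with the derivative of $F_{bc}$ at all vertices is
\[ G_{bc}=\sum_{e\neq b,c}\theta^e_{bc}L_{ebc}. \]
Now let $p$ be an added point on the plane $\ell_a=0$, and let $\xi\in E$ represent the component of $v$ at $p$. We have $\partial_\xi F_{bc}=\sum_{e\neq b,c}\xi(t_e)L_{ebc}$. Define a functional on $W$ by
\[ M_p(bc)=\frac{G_{bc}(p)-\partial_\xi F_{bc}(p)}{(\Pi/\ell_a)(p)}. \]
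Only the forms $L$ having $a$ among their indices are nonzero at $p$. So for $b,c\neq a$,
\begin{equation} \label{Mp}
M_p(bc)=\frac{\theta^a_{bc}-\xi(t_a)}{p(t_b)p(t_c)},\qquad
M_p(ab)=\sum_{e\neq a,b}\frac{\theta^e_{ab}-\xi(t_e)}{p(t_b)p(t_e)}.
\end{equation}

To prove firmness, assume that $\rho_{P^\star}(v)$ maps $V_u$ into the line spanned by the vector $\eps_i$ of $p_*$. For $F\in V_u$, the derivative of $F$ along $v$ then agrees with a form of degree $8$ at every point except possibly $p_*$. That form is determined by its values at the vertices. Therefore, for each added point $p\neq p_*$, the functional $M_p$ vanishes on $V_u$, and so it is a linear combination of our $24$ functionals. \\

\noindent\textbf{Step 1:} The number $\theta^a_{bc}$ depends only on $a$. \\

Let $p=p_{a,1}$ and $p'=p_{a,2}$, with components $\xi$ and $\xi'$. By (\ref{Mp}), on the pairs not containing $a$ we have
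\[ hM_p-h'M_{p'}=\xi'(t_a)-\xi(t_a), \]
which is a constant function. By Lemma \ref{independence}, the expressions for $M_p$ and $M_{p'}$ involve only functionals belonging to $a$. In particular, $M_p$ and $M_{p'}$ vanish on the pairs not containing $a$. So there is a number $c_a$ with
\[ \theta^a_{bc}=\xi(t_a)=\xi'(t_a)=c_a\qquad\text{for all }b,c\neq a. \]
The second formula in (\ref{Mp}) now shows that $M_p(ab)$ differs from $-(c_b-\xi(t_b))/p(t_b)^2$ by a constant multiple of $N_p(ab)$. Hence, for every added point $p\neq p_*$,
\begin{equation} \label{row}
\left(\frac{c_b-\xi(t_b)}{p(t_b)^2}\right)_{b\neq a}\in\operatorname{span}\big\{(N(ab))_{b\neq a}:N\text{ belongs to }a\big\}.
\end{equation}

\noindent\textbf{Step 2:} After subtracting a constant motion, $v$ is zero at all vertices. \\

Take $a=1$, and write $p=(t-t_1)g$ and $p'=(t-t_1)g'$. By (\ref{row}), there are scalars $\lambda,\mu,\lambda',\mu'$ such that both
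\[ \xi+\lambda p+\mu\,(t-t_1)\frac{g^2}{g'}\qquad\text{and}\qquad \xi'+\lambda'p'+\mu'\,(t-t_1)\frac{g'^2}{g} \]
take the value $c_b$ at $t_b$ for all $b\neq1$. Their difference, multiplied by $gg'$, is a polynomial of degree at most $7$ with ten zeros. So the two functions are equal, and the poles at the roots of $g'$ force $\mu=0$. Hence $c_b=(\xi+\lambda p)(t_b)$ for $b\neq1$. This also holds for $b=1$, by Step 1. Subtracting the constant motion $\xi+\lambda p$ preserves our hypothesis and makes every $c_b$ zero. The component of $v$ at $p_{abc}$ is then killed by $\ell_a$, $\ell_b$, and $\ell_c$, so it is zero in $E/\C p_{abc}$. \\

\noindent\textbf{Step 3:} The motion $v$ is now zero at every added point $p\neq p_*$. \\

Write $p=(t-t_a)g$. Since $\xi(t_a)=c_a=0$, we have $\xi=(t-t_a)m$ with $\deg m\leq2$. By (\ref{row}), the function $m/g^2$ agrees at ten points with a linear combination of the functions $1/g_{a,j}$, together with $1/g_*^2$ when $a=0$. All these functions vanish to order at least $2$ at infinity, and they have a common denominator of degree at most $9$. So the numerator of the difference has degree at most $7$, and the difference is identically zero. The linear combination has at most simple poles at the roots of $g$. Hence $g$ divides $m$, and $\xi\in\C p$. This proves that $P^\star$ is firm at $p_*$. \\

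\noindent\textbf{Step 4:} $P^\star$ is rigid. \\

Let $v\in\ker\rho_{P^\star}$. By firmness we may assume $v$ is supported at $p_*$, with component $\xi$. All the numbers $\theta^a_{bc}$ are then zero. The functional $M_{p_*}$ vanishes on $V(P^\star)$, so it is a combination of the $23$ functionals $N_p$, without $N_u$. Apply Lemma \ref{independence} with $a=0$ and $p=p_*$. By (\ref{Mp}), $hM_{p_*}$ is the constant $-\xi(t_0)$ on the pairs not containing $0$. Therefore $\xi(t_0)=0$, and only functionals belonging to $0$ occur in $M_{p_*}$.

Write $\xi=(t-t_0)m$. As in Steps 1 and 3, the function $m/g_*^2$ agrees at ten points, and hence identically, with a combination of $1/g_{0,1}$, $1/g_{0,2}$, and $1/g_*$. Thus $g_*$ divides $m$, so $\xi\in\C p_*$ and $v=0$.
\end{proof}


\end{document}
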